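# Matrix Riemann–Hilbert problems with arbitrary monodromy and determinants of Cauchy–Riemann operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the zeta-regularized determinant of the Dirac Laplacian on the Riemann sphere twisted by a monodromy representation of any rank, unitary or not. It is a constant times the product of the isomonodromic tau-function and its antiholomorphic partner, and we determine how the constant depends on the monodromy. Through branched coverings the result applies to flat bundles on every compact Riemann surface. For $2\times2$ problems with any number of singular points, the constant is a product of Barnes functions. As applications, we bound all branches of the tau-function for unitary monodromy, and prove crossing symmetry of the $c=1$ Runkel–Watts correlation functions for any number of points.

## 1. Introduction

Sato, Miwa and Jimbo [SMJ, JMU] introduced the tau-function of a Fuchsian system as a correlation function of free fermions with branch points. It should therefore be the determinant of a Cauchy–Riemann operator. Its zeros agree with this picture. By Malgrange's theorem [Ma], they are the configurations at which the Riemann–Hilbert (RH) problem has no solution, that is, at which the operator has a kernel.

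For hyperelliptic curves such determinants were found by Zamolodchikov [Za]. Korotkin [Ko] solved the RH problems with quasi-permutation monodromy and obtained $\tau=F\,\Theta[^{\mathbf p}_{\mathbf q}](0|\mathbf B)$. He conjectured that this is the Cauchy–Riemann determinant on the corresponding covering, and presented his results as steps towards a problem of Knizhnik [Kn]:

* Find the general relation between isomonodromic deformations and determinants of Cauchy–Riemann operators on Riemann surfaces.

For line bundles on coverings, the relation is now understood through bosonization [Fa] and the work of Kokotov and Korotkin [KK]. For general monodromy, Palmer [Pa] identified $\tau$ with a section of a determinant line bundle in a suitable trivialization. That construction involves no spectrum and leaves the normalization free. Dubédat [Du] obtained $\tau$ from lattice determinants for $2\times2$ monodromy with unipotent generators, and Tata [Ta] discussed the general case formally. For unitary monodromy, Meneses and Takhtajan [MT] studied a closely related Wess–Zumino action as a function of the bundle. We know of no computation of the spectral determinant for general monodromy with branch points. We give one here.

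Let $\rho$ be a $GL(N,\mathbb C)$ representation of $\pi_1(\mathbb{CP}^1\setminus\{\lambda_1,\dots,\lambda_M\})$ with local monodromies $e^{2\pi i\Theta_j}$. Assume that $\sum\operatorname{tr}\Theta_j=0$ and that the eigenvalues of the $\Theta_j$ lie in the strip $|\operatorname{Re}\theta|<1/2$. Let $\Delta_\rho$ be the operator $-\partial\bar\partial$ on spinors with monodromy $\rho$, and $\Delta_0$ the untwisted operator. Put
$$\mathcal B(x)=G(1+x)\,G(1-x),$$
where $G$ is the Barnes function. Our main result (Theorems 1 and 2) is
$$\frac{\det\Delta_\rho}{(\det\Delta_0)^N}=K\prod_{j=1}^M\det\mathcal B(\Theta_j),\qquad K=C(\rho)\,\tau\,\tilde\tau ,\qquad d\log K=\omega+\tilde\omega. \tag{1.1}$$
Here $\tilde\tau$ is the tau-function of the antiholomorphic RH problem with the same monodromy. For unitary $\rho$ it equals $\bar\tau$. The explicit forms $\omega,\tilde\omega$ are extensions of $d\log\tau$, $d\log\tilde\tau$ to variations of the monodromy, of the kind introduced in [ILP, BK]. Since $K=1$ for trivial data, no constant in (1.1) is left undetermined.

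The consequences are as follows.

* Formula (1.1) applies to flat bundles of any rank on any branched covering (Corollary 1).
* For unitary $\rho$, a single explicit function bounds every branch of $\tau$ (Theorem 3).
* The function $K$ factorizes when singular points collide (Theorem 4). For $N=2$ this gives $C(\rho)$ in closed form (Theorems 5 and 6).
* The average of $K$ over $SU(2)$ monodromy is the correlation function proposed by Runkel and Watts [RW], which is therefore crossing symmetric (Theorem 7). The idea of averaging over monodromy, and the case $M=4$, are due to Gavrylenko and Santachiara [GS].

We do not treat irregular singularities. For $N\ge3$, we determine $C(\rho)$ by its differential and do not have a closed expression for it.

The main tools are the Polyakov–Wiegmann–Quillen anomaly formula [PW, Qu] and an exact computation of the anomaly at a branch point. Section 2 defines the objects. Section 3 contains the spectral analysis and the variational formula, and Section 4 proves (1.1). Section 5 derives the consequences.

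## 2. Riemann–Hilbert problem and the twisted Cauchy–Riemann operator

### 2.1. Two Riemann–Hilbert problems and their tau-functions

By *monodromy data* we mean a representation $\rho$ together with logarithms $2\pi i\Theta_j$ of its local monodromies. We require that $\sum\operatorname{tr}\Theta_j=0$ and that no two eigenvalues of one $\Theta_j$ differ by a nonzero integer. The data are *principal* if all these eigenvalues lie in the strip $|\operatorname{Re}\theta|<1/2$. Jordan blocks are allowed.

We look for invertible matrix functions $\Psi$ (holomorphic) and $\tilde\Psi$ (antiholomorphic) on the universal cover of the punctured sphere. Both must have right monodromy $\rho$. With $x=z-\lambda_j=re^{i\varphi}$, they must have the local form
$$\Psi=g_j\,x^{\Theta_j},\qquad \tilde\Psi=\tilde g_j\,\bar x^{-\Theta_j}, \tag{2.1}$$
where $g_j$ is holomorphic, $\tilde g_j$ is antiholomorphic, and both are invertible at $\lambda_j$. Solutions are unique up to constant left factors.

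Put $Y_j=g_j(\lambda_j)$ and $\tilde Y_j=\tilde g_j(\lambda_j)$. Then
$$\partial\Psi\,\Psi^{-1}=\sum_j\frac{A_j}{z-\lambda_j},\qquad A_j=Y_j\Theta_jY_j^{-1},\qquad \sum_jA_j=0 .$$
The corresponding residues for $\tilde\Psi$ are $\tilde A_j=-\tilde Y_j\Theta_j\tilde Y_j^{-1}$. For fixed monodromy data, the tau-functions are defined by
$$d\log\tau=\sum_{j<k}\operatorname{tr}(A_jA_k)\,d\log(\lambda_j-\lambda_k),\qquad d\log\tilde\tau=\sum_{j<k}\operatorname{tr}(\tilde A_j\tilde A_k)\,d\log(\bar\lambda_j-\bar\lambda_k).$$

We use Malgrange's theorem [Ma] in the following form. If the problem for $\Psi$ is solvable for some configuration, then $\tau$ is holomorphic on the universal cover of the configuration space and vanishes exactly where the problem is unsolvable. The conjugate statement holds for $\tilde\tau$.

For fixed $\lambda_j$, the data for which both problems are solvable form a **connected** set containing the trivial data. Indeed, normalize $\Psi=I$ at the base point. These data then correspond to the points of the linear space $\{\sum A_j=0\}$ outside proper analytic subsets, namely the resonant systems and those for which $\tilde\Psi$ does not exist.

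### 2.2. The operator and its determinant

Fix a smooth conformal metric on $\mathbb{CP}^1$ which equals $|dz|^2$ on a disc $U$ containing all the $\lambda_j$. Let $S$ be the spinor bundle and $P:\Gamma(S)\to\Gamma(\bar S)$ the Cauchy–Riemann operator. On $U$ we have $P=\bar\partial$ and $P^*=-\partial$. The operator $P$ is invertible, and its inverse has the Cauchy kernel. Put $\Delta_0=P^*P$.

Let the data be principal. The operators $P,P^*$ act on vector-valued spinors $v$ with monodromy $\rho^{-1}$; we denote them there by $D^+,D^-$. Near $\lambda_j$ the function $w=e^{i\varphi\Theta_j}v$ is single-valued, and in terms of $w$
$$D^+=r^{-\Theta_j}\,\bar\partial\,r^{\Theta_j},\qquad D^-=-r^{\Theta_j}\,\partial\,r^{-\Theta_j}. \tag{2.2}$$
Choose a Hermitian norm on the flat bundle which equals $|w|$ near each $\lambda_j$. We consider the operator
$$\mathbb D=\begin{pmatrix}0&D^-\\D^+&0\end{pmatrix}$$
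on the domain
$$\{w\in L^2:\ \mathbb Dw\in L^2\text{ off the points},\ \ r^{-1/2}w\in L^2\text{ near the points}\}. \tag{2.3}$$
Write $\mathbb D^2=\Delta^+\oplus\Delta^-$ and $\Delta_\rho=\Delta^+$. Its determinant is $e^{-\zeta'(0)}$, where $\zeta(u)=\sum\mu_k^{-u}$ and the eigenvalues $\mu_k$ are counted with algebraic multiplicity. We show below that this is well defined. If $\mathbb D$ has a kernel, we set the determinant equal to zero.

When both RH problems are solvable, the matrix
$$h=\Psi\tilde\Psi^{-1}$$
is single-valued and equals $g_j\,r^{2\Theta_j}\tilde g_j^{-1}$ near $\lambda_j$. The substitution $v\mapsto\Psi v$ turns $\Delta_\rho$ into
$$\Delta_h=hP^*h^{-1}P. \tag{2.4}$$

We also need a smooth version of $h$. Take disjoint discs centred at the $\lambda_j$. Let $\ell_j(r)$ be a smooth function which is constant near $r=0$ and equals $\log r^2$ near the boundary of the $j$th disc. Define $h_s$ to be $h$ outside the discs and
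$$h_s=g_j\exp\big(\Theta_j[(1-s)\ell_j+s\log r^2]\big)\tilde g_j^{-1},\qquad 0\le s\le1, \tag{2.5}$$
inside them. Then $h_1=h$, while $h_0$ is smooth on the whole sphere. Green's formula gives
$$\frac1\pi\int\partial\bar\partial\ell_j\,d^2z=1,\qquad \frac1\pi\int\log r^2\,\partial\bar\partial\ell_j\,d^2z=\ell_j(0). \tag{2.6}$$
Put $c_j=\frac1\pi\int\ell_j\,\partial\bar\partial\ell_j\,d^2z$ and
$$K=\frac{\det\Delta_{h_0}}{(\det\Delta_0)^N}\,\exp\Big(-\frac12\sum_jc_j\operatorname{tr}\Theta_j^2\Big). \tag{2.7}$$
This definition makes sense for all monodromy data, principal or not. We set $K=0$ if either RH problem is unsolvable.

## 3. Spectral analysis near a branch point. Variational formulas

### 3.1. The model operator

Let $\mathbb D_\Theta$ be the operator (2.2), (2.3) on the whole plane, with one singular point at $0$. The eigenvalues of $\Theta$ lie in the strip. The letters $\psi$ and $\gamma$ denote the digamma function and Euler's constant.

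**Lemma 1.**

(a) *The operator $\mathbb D_\Theta$ is closed. Near $0$, its graph norm controls $\|r^{-1/2}w\|_{L^2}$ and $\|w\|_{H^{1/4}}$.*

(b) *It is similar to a self-adjoint operator, locally uniformly in $\Theta$.*

(c) *Let $\chi$ be a radial cutoff equal to $1$ near $0$, and $Z$ a constant matrix. Up to $O(t^\infty)$ as $t\to0$,*
$$\operatorname{Tr}\chi Z\,(e^{-t\Delta^+}-e^{-t\Delta^-})=\operatorname{tr}Z\Theta,$$
$$\operatorname{Tr}\chi Z\log r^2\,(e^{-t\Delta^+}-e^{-t\Delta^-})=\operatorname{tr}Z\big[\Theta(\log t+\gamma)+(\log\mathcal B)'(\Theta)\big].$$

*Proof.* (a) A right inverse $T$ of $D^+$ has kernel $\pi^{-1}(|y|/|x|)^\Theta(x-y)^{-1}$. For some $\alpha<1/2$, the kernel of $r^{-1/2}Tr^{-1/2}$ is dominated by a multiple of
$$|x|^{-1/2}|y|^{-1/2}\max(|x|/|y|,\,|y|/|x|)^\alpha\,|x-y|^{-1}.$$
The Schur test with the function $1/|y|$ shows that this kernel defines a bounded operator.

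Let $w$ be in the domain, and let $f$ be the restriction of $D^+w$ to a disc. Then $r^\Theta(w-Tf)$ is holomorphic in the punctured disc. The condition $r^{-1/2}w\in L^2$ excludes a singularity at $0$. This gives closedness and the first estimate.

By Hölder's inequality, $w/r\in L^q$ for $q<4/3$. Hence $\bar\partial w\in L^q$ across $0$, and so $w\in H^{1/4}$ locally. The operator $D^-$ is treated in the same way.

(b) First take $\Theta=\theta$ scalar. On pairs $(f_+(r)e^{ik\varphi},f_-(r)e^{i(k+1)\varphi})$ we have
$$D^+=\tfrac12\Big(\partial_r-\frac\nu r\Big),\qquad D^-=-\tfrac12\Big(\partial_r+\frac{\nu+1}r\Big),\qquad\nu=k-\theta .$$
Apply to $(f_+,f_-)$ the Hankel transforms of orders $(\nu,\nu+1)$ if $k\ge0$, and of orders $(-\nu,-\nu-1)$ if $k<0$. All these orders have real part greater than $-1/2$.

The Hankel transform of order $\nu$ is a bounded involution of $L^2(r\,dr)$ which depends holomorphically on $\nu$ for $\operatorname{Re}\nu>-1$ [BDG]. Its Mellin multiplier has modulus $|\Gamma(\frac{\nu+1+iy}2)/\Gamma(\frac{\nu+1-iy}2)|$. This is bounded uniformly in $k$ and $y$, because $\operatorname{Im}\psi$ is bounded on the half-plane $\operatorname{Re}\geq1/4$.

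By the Bessel recurrences, the transforms turn the differential expression into multiplication by $\pm\frac p2\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Finite sums of modes with transforms in $C_c^\infty(0,\infty)$ form a core for this multiplication operator, and they belong to (2.3). So the closed operator $\mathbb D_\theta$ extends it.

The extension is not proper, because $\mathbb D_\theta-\mu$ is injective for $\mu\notin\mathbb R$. Indeed, in each mode a solution which decays at infinity consists of the Macdonald functions of orders $\nu$ and $\nu+1$. One of these orders has real part of modulus greater than $1/2$, which violates (2.3).

For a matrix $\Theta$, use the holomorphic functional calculus in $\theta$. Injectivity follows by putting $\Theta$ in triangular form.

(c) Again it suffices to treat scalar $\theta$. By (b), the operators $\Delta^+$ and $\Delta^-$ have the same Hankel order in every angular mode except the zeroth. There the orders are $-\theta$ and $\theta$.

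By Weber's integral, the heat kernel of order $\nu$ on the diagonal is $\frac12e^{-y}I_\nu(y)\,dy$, where $y=2r^2/t$. The difference of the two kernels is therefore $\pi^{-1}\sin(\pi\theta)\,e^{-y}K_\theta(y)\,dy$. It decays exponentially, so $\chi$ may be dropped. We have
$$\int_0^\infty y^ue^{-y}K_\theta(y)\,dy=\frac{\sqrt\pi\,\Gamma(1+u+\theta)\Gamma(1+u-\theta)}{2^{1+u}\,\Gamma(u+3/2)} .$$
The value at $u=0$ gives the first formula. The derivative at $u=0$, together with $\log r^2=\log y+\log(t/2)$ and $\psi(3/2)=2-\gamma-2\log2$, gives
$$\theta\,[\log t+\gamma+\psi(1+\theta)+\psi(1-\theta)-2].$$
The second formula now follows from the standard identity
$$(\log\mathcal B)'(\theta)=\theta\,[\psi(1+\theta)+\psi(1-\theta)-2]. \tag{3.1}$$
$\square$

By the proof of (a), elements of $\ker D^+$ are holomorphic spinors with values in the extension of the flat bundle in which $x^{\Theta_j}v$ is regular. This extension has degree zero. It is trivial exactly when $\Psi$ exists, and otherwise it admits a holomorphic spinor. The same holds for $D^-$ and $\tilde\Psi$. Hence

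$$\ker\mathbb D=0\iff\text{both RH problems are solvable.} \tag{3.2}$$

### 3.2. The resolvent and the heat operator

Call $\mathbb D$ *admissible* if it is the Dirac operator of a smooth connection on the punctured sphere and has the form (2.2), (2.3) near the punctures, with exponents in the strip. The connection need not be flat or unitary.

**Lemma 2.** *Let $\mathbb D$ be admissible and $\delta>0$.*

(a) *For large $|\mu|$ with $|\operatorname{Im}\mu|\ge\delta|\mu|$, the resolvent $R=(\mathbb D-\mu)^{-1}$ exists and has norm $O(|\mu|^{-1})$. The operator norm of $r^{-1/2}R$ and the Schatten norm $\|R\|_9$ stay bounded.*

(b) *Let $X=O(|\log r|)$ be a matrix function. Let $\mathbb D'$ be an admissible or model operator which coincides with $\mathbb D$ near $\operatorname{supp}X$. Then $\operatorname{Tr}Xe^{-t\mathbb D^2}-\operatorname{Tr}Xe^{-t\mathbb D'^2}=O(t^\infty)$.*

*The estimates are uniform for $|\arg t|\le\pi/4$ and in compact families.*

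*Proof.* (a) Away from the punctures, $\mathbb D$ is a bounded perturbation of a self-adjoint Dirac operator. Near them, Lemma 1(b) applies. Patch the local resolvents with cutoffs which are constant near the punctures. Commutators with such cutoffs are bounded, so the left and right errors are $O(|\mu|^{-1})$. This proves the first claim. The others follow from Lemma 1(a), since the embedding $H^{1/4}\subset L^2$ on a compact surface lies in the Schatten class $S_9$.

(b) Choose cutoffs $\chi_0,\dots,\chi_n$ supported where the two operators agree, with $\chi_0=1$ near $\operatorname{supp}X$ and $\chi_{i+1}=1$ near $\operatorname{supp}\chi_i$. Put $e_i=[\mathbb D,\chi_i]$. Repeated use of $[\chi_i,R]=Re_iR$ gives
$$X(R'-R)\chi_0=XR\,e_1R\,e_2\cdots R\,e_nR'\chi_0 .$$
By (a), this has trace norm $O(|\mu|^{10-n})$. Integrate it against $e^{-t\mu^2}$ over the boundary of $\{|\mu|\le|t|^{-1/2}\}\cup\{|\operatorname{Im}\mu|\le\delta|\mu|\}$, with $\delta$ small. Since $n$ is arbitrary, (b) follows. $\square$

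So $\Delta^+$ has discrete spectrum, all but finitely many of its eigenvalues lie in any given sector around $\mathbb R_+$, and $e^{-t\Delta^+}$ is of trace class.

It is convenient to use the cut-off determinant
$$\det\nolimits_t\Delta=\prod_ke^{-E_1(t\mu_k)},\qquad E_1(x)=\int_x^\infty e^{-u}\,\frac{du}u .$$
The function $e^{-E_1}$ is entire, so no branch has to be chosen. We have $t\partial_t\log\det_t\Delta=\operatorname{Tr}e^{-t\Delta}$. If this trace equals $a/t+b+O(t)$, the Mellin transform continues $\zeta$ to $\operatorname{Re}u>-1$ and gives
$$\log\det\nolimits_t\Delta=-a/t+b(\log t+\gamma)+\log\det\Delta+O(t). \tag{3.3}$$
The branches of $\mu_k^{-u}$ chosen for finitely many eigenvalues do not affect $\det\Delta$.

### 3.3. Variational formulas

**Lemma 3.** *Let $h_s$ be a smooth family of smooth maps $\mathbb{CP}^1\to GL(N,\mathbb C)$, or the family (2.5) with principal data. Put $X=\dot h_sh_s^{-1}$. Then*
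$$\frac d{ds}\log\det\nolimits_t\Delta_{h_s}=\operatorname{Tr}Xe^{-t\Delta^+}-\operatorname{Tr}Xe^{-t\Delta^-}. \tag{3.4}$$

*Proof.* Factor $h_s=a_sb_s$. In the smooth case take $a_s=I$. For (2.5), take $a_s=g_jr^{s\Theta_j}$ near $\lambda_j$ and interpolate to $I$ outside the discs, holomorphically in $s$. Conjugation by $a_s$ gives an admissible operator on a fixed $L^2$ space, with exponents $s\Theta_j$:
$$D^+=a_s^{-1}Pa_s,\qquad D^-=b_sP^*b_s^{-1}.$$
Its inverses are $T^+=a_s^{-1}P^{-1}a_s$ and $T^-=b_s(P^*)^{-1}b_s^{-1}$.

Near $(\lambda_j,\lambda_j)$, the kernels of $T^\pm$ differ from the model kernels by $O(|x|^{-\alpha}|y|^{-\alpha})$ with $\alpha<1/2$. Thus $r^{-1/2}T^\pm r^{-1/2}$ are bounded, also for complex $s$ near $[0,1]$. By Lemma 1(a), the $T^\pm$ are differentiable in $s$ in the $S_9$ norm.

Put $\xi=a_s^{-1}\dot a_s$ and $\eta=\dot b_sb_s^{-1}$. Both are $O(|\log r|)$, and $\xi+\eta=a_s^{-1}Xa_s$. The operator $T=T^+T^-=(\Delta^+)^{-1}$ satisfies
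$$\dot T=-\xi T+T^+(\xi+\eta)T^--T\eta .$$
Write $\sum_kE_1(t\mu_k)$ as the trace of a Cauchy integral of the resolvent and differentiate. The left side of (3.4) becomes $-\operatorname{Tr}(\Delta^+e^{-t\Delta^+}\dot T)$.

Now insert $\dot T$ and use $T^-\Delta^+e^{-t\Delta^+}T^+=e^{-t\Delta^-}$. This gives (3.4). The cyclic permutations are legitimate: the products of $T^\pm$ with $\xi$ and $\eta$ are bounded, and they are the norm limits of the products with $\xi,\eta$ truncated near the punctures. $\square$

For smooth $h$, the operators $\Delta^\pm$ are of Laplace type. In a Euclidean chart $\Delta^--\Delta^+=\bar\partial(\partial h\,h^{-1})$, and in general the curvature of the sphere contributes equally to both. The first two heat coefficients [Gi] therefore give
$$\operatorname{Tr}Xe^{-t\Delta^+}-\operatorname{Tr}Xe^{-t\Delta^-}=\frac1\pi\int\operatorname{tr}\big(X\,\bar\partial(\partial h\,h^{-1})\big)\,d^2z+O(t). \tag{3.5}$$
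Together with (3.3) and (3.4), this yields the anomaly formula of [PW, Qu]:
$$\delta\log\det\Delta_h=\frac1\pi\int\operatorname{tr}\big(\delta h\,h^{-1}\,\bar\partial(\partial h\,h^{-1})\big)\,d^2z . \tag{3.6}$$

## 4. Computation of the determinant

Let $\delta$ denote a variation of the points and of the monodromy data, taken at fixed $z$. Define
$$\omega=\sum_j\operatorname{tr}\Theta_j\,(g_j^{-1}\delta g_j)(\lambda_j),\qquad \tilde\omega=-\sum_j\operatorname{tr}\Theta_j\,(\tilde g_j^{-1}\delta\tilde g_j)(\lambda_j). \tag{4.1}$$
Since $\sum A_j=\sum\tilde A_j=0$, these forms do not depend on the normalization of $\Psi$ and $\tilde\Psi$.

**Theorem 1.** *The function $K$ does not depend on the metric or on the $\ell_j$, and it equals $1$ for trivial data. Where $K\ne0$,*
$$\delta\log K=\omega+\tilde\omega . \tag{4.2}$$
*Fix monodromy data for which each of the two RH problems is solvable for some configuration. Then, on the whole universal cover of the configuration space,*
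$$K=C\,\tau\,\tilde\tau \tag{4.3}$$
*with a constant $C\neq0$.*

*Proof.* Apply (3.6) to $h_0$. Outside the discs, $\partial h_0\,h_0^{-1}=\partial\Psi\,\Psi^{-1}$ is holomorphic, so the integrand vanishes. In the $j$th disc,
$$\bar\partial(\partial h_0\,h_0^{-1})=\partial\bar\partial\ell_j\cdot g_j\Theta_jg_j^{-1}.$$
The integrand there is
$$\partial\bar\partial\ell_j\,\Big[\operatorname{tr}\Theta_jg_j^{-1}\delta g_j-\operatorname{tr}\Theta_j\tilde g_j^{-1}\delta\tilde g_j+\ell_j\operatorname{tr}\Theta_j\delta\Theta_j+\delta\ell_j\operatorname{tr}\Theta_j^2\Big].$$
The first two terms in the bracket are harmonic, and $\pi^{-1}\partial\bar\partial\ell_j$ is radial with mass $1$. These terms therefore contribute their values at $\lambda_j$.

The last two terms contribute $\frac12\delta(c_j\operatorname{tr}\Theta_j^2)$. For a change in the shape of $\ell_j$, this follows by integration by parts. For a translation of $\ell_j$, the last term integrates to zero by symmetry. This proves (4.2) and the independence of $\ell_j$.

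For trivial data $h_0=I$ and $K=1$. By the connectedness noted in §2.1, this value and (4.2) determine $K$. In particular, $K$ does not depend on the metric.

Now keep the monodromy data fixed, and keep $\Psi(\infty)$ fixed. Then
$$\delta\Psi\,\Psi^{-1}=-\sum_k\frac{A_k\,d\lambda_k}{z-\lambda_k},\qquad g_j^{-1}\delta g_j=\frac{\Theta_j-g_j^{-1}A_jg_j}{x}\,d\lambda_j-\sum_{k\ne j}\frac{g_j^{-1}A_kg_j}{z-\lambda_k}\,d\lambda_k .$$
At $x=0$ the first term on the right is a commutator with $\Theta_j$, so it does not contribute to $\omega$. The remaining terms give
$$\omega=\sum_k\sum_{j\ne k}\frac{\operatorname{tr}A_jA_k}{\lambda_k-\lambda_j}\,d\lambda_k=d\log\tau .$$
In the same way $\tilde\omega=d\log\tilde\tau$. Thus (4.3) holds on the complement of the two Malgrange divisors, which is connected. On the divisors both sides vanish. $\square$

**Theorem 2.** *For principal data the determinant of $\Delta_\rho$ is well defined, and*
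$$\det\Delta_\rho=(\det\Delta_0)^N\,K\,\prod_j\det\mathcal B(\Theta_j). \tag{4.4}$$

*Proof.* If one of the RH problems is unsolvable, both sides vanish by (3.2). Otherwise, apply Lemma 3 to (2.5), with the discs inside $U$. In the frame of that lemma, $X=\Theta_j(\log r^2-\ell_j)$ near $\lambda_j$, and $X=0$ outside the discs.

Split $X$ by a radial cutoff supported where $\ell_j$ is constant. By Lemma 2(b), the outer part can be computed from (3.5), and the inner part from Lemma 1(c) with exponent $s\Theta_j$. By (2.6), the outer part contributes
$$(1-s)\operatorname{tr}\Theta_j^2\;\frac1\pi\int(\log r^2-\ell_j)\,\partial\bar\partial\ell_j\,d^2z=(1-s)(\ell_j(0)-c_j)\operatorname{tr}\Theta_j^2 .$$
The inner part contributes
$$s\operatorname{tr}\Theta_j^2\,(\log t+\gamma-\ell_j(0))+\operatorname{tr}\Theta_j(\log\mathcal B)'(s\Theta_j).$$
The errors are $O(t)$, uniformly in $s$. When we integrate over $s$, the terms with $\ell_j(0)$ cancel, and we get
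$$\log\frac{\det_t\Delta_\rho}{\det_t\Delta_{h_0}}=\sum_j\Big[\tfrac12\operatorname{tr}\Theta_j^2\,(\log t+\gamma-c_j)+\operatorname{tr}\log\mathcal B(\Theta_j)\Big]+O(t).$$
This holds in a sector of the $t$-plane, so it may be differentiated. Hence $\operatorname{Tr}e^{-t\Delta_\rho}$ has an expansion $a/t+b+O(t)$, and the determinant exists. Comparison with (3.3) and (2.7) gives (4.4). $\square$

**Remark 1.** For $N=1$ the theorem gives
$$\frac{\det\Delta_\rho}{\det\Delta_0}=\prod_j\mathcal B(\theta_j)\prod_{j<k}|\lambda_j-\lambda_k|^{2\theta_j\theta_k},$$
a two-dimensional analogue of the Fisher–Hartwig formula. For data which are not principal, (2.7) and (4.3) still express $\tau\tilde\tau$ as a zeta-determinant, that of the smooth operator $\Delta_{h_0}$.

**Remark 2.** At fixed $\lambda_j$, formula (4.2) reads
$$\delta\log K=\sum_j\operatorname{tr}\Theta_j\,\big(Y_j^{-1}\delta Y_j-\tilde Y_j^{-1}\delta\tilde Y_j\big). \tag{4.5}$$
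The right side is unchanged if $\Theta_j$ is conjugated by a variable matrix and $Y_j,\tilde Y_j$ are both multiplied on the right by that matrix.

Multiplying the local parameter by $b$ replaces $Y_j$ by $Y_jb^{-\Theta_j}$ and $\tilde Y_j$ by $\tilde Y_j\bar b^{\Theta_j}$. Integrating (4.5) from the trivial data, we obtain for every Möbius map $f$
$$K(f(\lambda))=K(\lambda)\prod_j|f'(\lambda_j)|^{-\operatorname{tr}\Theta_j^2}. \tag{4.6}$$
We use this to define $K$ when one of the points is $\infty$, with local parameter $1/z$. Formula (4.5) remains valid in that case.

## 5. Tau-functions and determinants: applications

### 5.1. Branched coverings

Let $\Pi:\mathcal L\to\mathbb{CP}^1$ be a branched covering with branch values $\lambda_j\in U$, equipped with the pulled-back metric. Fix a spinor bundle on $\mathcal L$ and a flat bundle $V$ of any rank. Let $\Delta_{\mathcal L,V}$ be the twisted Dirac Laplacian, with the condition (2.3) at the ramification points.

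Away from these points, the spinor bundle is $\Pi^*S\otimes\varepsilon$, where $\varepsilon$ is a flat line bundle with holonomy $\pm1$. Let $\rho$ be the monodromy of $\Pi_*(V\otimes\varepsilon)$.

**Corollary 1.** *As a function of the branch values, $\det\Delta_{\mathcal L,V}=\mathrm{const}\cdot\tau\tilde\tau$, where $\tau,\tilde\tau$ are the tau-functions of the principal data of $\rho$, provided the determinant does not vanish identically. Its dependence on $V$ is given by (4.2).*

*Proof.* At a ramification point $z=\xi^k$, the spinors $\xi^m\sqrt{d\xi}$ with $0\le m<k$ have exponents $(m+\frac12)/k-\frac12$ with respect to $\sqrt{dz}$. These exponents lie in the strip and sum to zero. The direct image identifies the $L^2$ spaces, the operators and the domains. Now apply Theorems 1 and 2. $\square$

For a unitary line bundle and simple ramification, Korotkin's formula for $\tau$ gives $\det\Delta_{\mathcal L,V}=\mathrm{const}\cdot|F\,\Theta[^{\mathbf p}_{\mathbf q}](0|\mathbf B)|^2$. This is the interpretation proposed in [Ko]. The corollary extends it to every rank and to non-unitary holonomy.

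### 5.2. Unitary monodromy

For unitary $\rho$ the $\Theta_j$ are Hermitian, and we may take $\tilde\Psi=(\Psi^*)^{-1}$. Then $\tilde\tau=\bar\tau$, the matrix $h_0$ is positive definite, and $K=C|\tau|^2$ with $C>0$.

**Theorem 3.** *Let $\rho$ be unitary. If the discs $|z-\lambda_j|<\varepsilon_j$ are disjoint, then every branch of $\tau$ satisfies*
$$C|\tau|^2=K\le\prod_j\varepsilon_j^{-\operatorname{tr}\Theta_j^2},$$
*with the same constant $C$.*

*Proof.* We use the positivity argument familiar from Donaldson's functional [Do]. Write $h_0=e^\phi$ with $\phi$ Hermitian. By (3.6) and integration by parts,
$$\frac d{ds}\log\det\Delta_{e^{s\phi}}=-\frac1\pi\int_0^s\!du\int\operatorname{tr}\big((\partial\phi)^*e^{u\phi}\,\partial\phi\,e^{-u\phi}\big)\,d^2z\le0 .$$
So $\det\Delta_{h_0}\le(\det\Delta_0)^N$. Let $\ell_j$ tend to $2\log\max(r,\varepsilon_j)$ through subharmonic functions. Then $c_j\to2\log\varepsilon_j$, and (2.7) gives the bound. $\square$

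### 5.3. Collision of singular points

Let $\lambda_j=t\mu_j$ for $j\le m$, where $t>0$, and keep the other points fixed and nonzero. Suppose that the monodromy around this cluster is $e^{2\pi i\Lambda}$, where the eigenvalues of $\Lambda$ lie in the strip and $\operatorname{tr}\Lambda=\sum_{j\le m}\operatorname{tr}\Theta_j$.

Restricting $\rho$ to the two sides gives two sets of data:

* inner data at $\mu_1,\dots,\mu_m,\infty$, with exponent $-\Lambda$ at $\infty$;
* outer data at $0,\lambda_{m+1},\dots,\lambda_M$, with exponent $\Lambda$ at $0$.

**Theorem 4.** *If $K_{\rm in}K_{\rm out}\ne0$, then for some $\kappa>0$*
$$K=t^{\operatorname{tr}\Lambda^2-\sum_{j\le m}\operatorname{tr}\Theta_j^2}\;K_{\rm in}\,K_{\rm out}\,\big(1+O(t^\kappa)\big),\qquad t\to0 .$$

*Proof.* We use the matching of solutions which goes back to Jimbo [Ji]. Normalize
$$\Psi_{\rm out}=g_0(z)z^\Lambda,\quad g_0(0)=I,\qquad \Psi_{\rm in}=g_\infty(y)y^\Lambda,\quad g_\infty(\infty)=I.$$
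With this normalization, the points $0$ and $\infty$ contribute nothing to (4.5). Let $B_j$ be the inner residues, so that $\sum B_j=\Lambda$.

The data are parametrized by the inner and outer residues, which satisfy one linear relation. The condition on $\Lambda$ defines a star-shaped open set, from which proper analytic subsets are removed. So our data can be joined to the trivial data by a path along which the hypotheses hold.

The eigenvalues of $\Lambda$ differ in real part by less than $1$. Hence, uniformly near this path,
$$t^{1-\kappa}\,\|\operatorname{Ad}t^{\Lambda}\|=O(1)$$
for some $\kappa>0$. On a small fixed circle around $0$, the functions $g_0(z)\,t^\Lambda\Psi_{\rm in}(z/t)$ and $\Psi_{\rm out}(z)$ therefore differ by a single-valued left factor $I+O(t^\kappa)$. Solving this small-norm RH problem gives
$$\Psi=R\,\Psi_{\rm out}\ \text{ outside},\qquad \Psi=\Phi(z)\,t^\Lambda\Psi_{\rm in}(z/t)\ \text{ inside}.$$
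Here $R=I+O(t^\kappa)$ and $\Phi=g_0+O(t^\kappa)$ are holomorphic in their regions. Everything is holomorphic in the data, so these estimates may be differentiated.

For $j\le m$ we get $Y_j=\Phi(t\mu_j)\,t^\Lambda\,Y_j^{\rm in}\,t^{-\Theta_j}$. Thus
$$\operatorname{tr}\Theta_jY_j^{-1}\delta Y_j=\operatorname{tr}\big[t^\Lambda B_jt^{-\Lambda}(\Phi^{-1}\delta\Phi)(t\mu_j)\big]+\operatorname{tr}B_jt^{-\Lambda}\delta t^\Lambda+\operatorname{tr}\Theta_j(Y_j^{\rm in})^{-1}\delta Y_j^{\rm in}-\log t\operatorname{tr}\Theta_j\delta\Theta_j .$$
Sum over $j\le m$. In the first terms we may replace $t\mu_j$ by $0$, with error $O(t^\kappa)$. Their sum is then $\operatorname{tr}\Lambda(\Phi^{-1}\delta\Phi)(0)=O(t^\kappa)$. The second terms sum to $\log t\operatorname{tr}\Lambda\delta\Lambda$. Therefore
$$\omega=\omega_{\rm in}+\omega_{\rm out}+\tfrac12\log t\;\delta\Big(\operatorname{tr}\Lambda^2-\sum_{j\le m}\operatorname{tr}\Theta_j^2\Big)+O(t^\kappa).$$
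The same formula holds for $\tilde\omega$. Add the two and integrate along the path. $\square$

### 5.4. $2\times2$ problems: the constant and crossing symmetry

Let $\rho$ take values in $SL(2,\mathbb C)$, and let $\Theta_j$ have eigenvalues $\pm\theta_j$ with $2\theta_j\notin\mathbb Z$. Put
$$C_3(a,b,c)=\frac{\mathcal B(a+b+c)\,\mathcal B(a+b-c)\,\mathcal B(a-b+c)\,\mathcal B(-a+b+c)}{\mathcal B(2a)\,\mathcal B(2b)\,\mathcal B(2c)} .$$

**Theorem 5.** *For the three points $0,1,\infty$ and $\theta_1\pm\theta_2\pm\theta_3\notin\mathbb Z$, we have $K=C_3(\theta_1,\theta_2,\theta_3)$.*

*Proof.* By analyticity we may take the $\theta_j$ small and generic. Normalize $\det\Psi=\det\tilde\Psi=1$. Diagonalize each $\Theta_j$ as in Remark 2, using a basis of determinant $1$ whose first vector is $f_j$. Write $Y_j=(v_j,v_j')$ and $[u,v]=\det(u,v)$. Put
$$s=\theta_1+\theta_2+\theta_3,\qquad s_k=s-2\theta_k.$$

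Then $\omega=\sum2\theta_j[\delta v_j,v_j']$. This form vanishes on simultaneous $SL(2)$ motions of the $v_j$, and it takes the value $2\theta_j$ on the scaling of $v_j$. These six directions span all variations of $(v_1,v_2,v_3)$. Hence
$$\omega=\sum s_k\,\delta\log[v_i,v_j],\qquad \tilde\omega=-\sum s_k\,\delta\log[\tilde v_i,\tilde v_j],$$
where $(i,j,k)$ runs over the cyclic permutations of $(1,2,3)$.

The scalar function $[\Psi f_1,v_2]$ satisfies Riemann's equation with exponents $\pm\theta_1$ at $0$, $-\theta_2$ and $1+\theta_2$ at $1$, and $\pm\theta_3$ at $\infty$. So it equals
$$[v_1,v_2]\;z^{\theta_1}(1-z)^{-\theta_2}\,{}_2F_1(\theta_1-\theta_2+\theta_3,\ \theta_1-\theta_2-\theta_3;\ 1+2\theta_1;\ z).$$
Let $z\to1$ and use Gauss's formula, with $1-z$ as local parameter. We obtain
$$[v_1,v_2]=[f_1,f_2]\,\frac{\Gamma(1+s)\,\Gamma(1+s_3)}{\Gamma(1+2\theta_1)\,\Gamma(1+2\theta_2)} .$$
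For $[\tilde v_1,\tilde v_2]$ the same formula holds with every $\theta_j$ replaced by $-\theta_j$.

The Möbius maps permuting $0,1,\infty$ change the local parameters only by signs, and these affect $v_j$ and $\tilde v_j$ equally. So the ratios $[v_i,v_j]/[\tilde v_i,\tilde v_j]$ for the other two pairs follow by symmetry. With $L(x)=\log\frac{\Gamma(1+x)}{\Gamma(1-x)}$, we find
$$\delta\log K=s\,\delta L(s)+\sum_ks_k\,\delta L(s_k)-\sum_j2\theta_j\,\delta L(2\theta_j).$$
By (3.1), $x\,\delta L(x)=\delta(\log\mathcal B(x)+x^2)$. Moreover $s^2+\sum s_k^2=\sum(2\theta_j)^2$. Hence $K/C_3$ is constant, and it tends to $1$ at the trivial data. $\square$

Now let $M\ge4$, with $\lambda_1=0$, $\lambda_{M-1}=1$ and $\lambda_M=\infty$. For $1\le k\le M-3$ put $q_k=\lambda_{k+1}/\lambda_{k+2}$. Let $e^{\pm2\pi i\sigma_k}$ be the eigenvalues of the monodromy around $\lambda_1,\dots,\lambda_{k+1}$. Set $\sigma_0=\theta_1$ and $\sigma_{M-2}=\theta_M$.

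Let $\mathcal X$ be the manifold of pairs $([\rho],\sigma)$ with $2\sigma_k\notin\mathbb Z$ and $\sigma_{k-1}\pm\theta_{k+1}\pm\sigma_k\notin\mathbb Z$. It is connected: for fixed $\sigma$, the representation is determined by gluing parameters in $(\mathbb C^*)^{M-3}$.

Denote by
$$\mathcal F(\sigma;\lambda)=\prod_{k=1}^{M-3}\lambda_{k+1}^{\sigma_k^2-\sigma_{k-1}^2-\theta_{k+1}^2}\,\big(1+O(q)\big)$$
the $c=1$ Virasoro conformal block with external weights $\theta_j^2$ and internal weights $\sigma_k^2$.

We quote the following expansion. It was conjectured in [GIL], derived in [ILT], and proved for all $M$ in [GL], where the blocks appear in the combinatorial form established in [AFLT]. For small $q$, the tau-function can be normalized as a locally uniformly convergent series
$$\tau_\sigma=\sum_{n\in\mathbb Z^{M-3}}\kappa_n\,\mathcal F(\sigma+n;\lambda),\qquad\kappa_0=1. \tag{5.1}$$
The $\kappa_n$ are holomorphic and nonzero on $\mathcal X$, and $\tau_{\sigma+n}=\tau_\sigma/\kappa_n$. Twisting the gluing along the $k$th curve by $\operatorname{diag}(e^{i\eta_k/2},e^{-i\eta_k/2})$, for each $k$, multiplies $\kappa_n$ by $e^{in\cdot\eta}$. We normalize $\tilde\tau_\sigma$ in the same way, with coefficients $\tilde\kappa_n$.

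**Theorem 6.** *On $\mathcal X$,*
$$K=\mathcal C(\sigma)\,\tau_\sigma\,\tilde\tau_\sigma,\qquad \mathcal C(\sigma)=\prod_{k=1}^{M-2}C_3(\sigma_{k-1},\theta_{k+1},\sigma_k).$$

*Proof.* By Theorem 1, the ratio $K/(\tau_\sigma\tilde\tau_\sigma)$ is independent of $\lambda$ and holomorphic on $\mathcal X$. Suppose that $|\operatorname{Re}\sigma_k|<1/2$ for $1\le k\le M-3$, and let $q_1,q_2,\dots$ tend to $0$ successively. The term $n=0$ then dominates (5.1), and Theorems 4 and 5 show that the ratio is $\mathcal C(\sigma)$. The general case follows because $\mathcal X$ is connected. $\square$

Together with Theorem 2, this gives the determinant in closed form in terms of the tau-function of the Garnier system, which for $M=4$ is the sixth Painlevé equation.

Finally, let the $\theta_j$ be real. Put $\mathcal P(a,b,c)=1$ if there are three matrices in $SU(2)$ with product $I$ and with eigenvalues $e^{\pm2\pi ia}$, $e^{\pm2\pi ib}$, $e^{\pm2\pi ic}$. Otherwise put $\mathcal P=0$. Up to the normalization of the fields, $\mathcal PC_3$ is the structure constant of [RW], and the $M$-point function proposed there is
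$$Z(\lambda)=\int_{\mathbb R^{M-3}}\prod_{k=1}^{M-2}(\mathcal PC_3)(\sigma_{k-1},\theta_{k+1},\sigma_k)\;|\mathcal F(\sigma;\lambda)|^2\,d\sigma . \tag{5.2}$$

**Theorem 7.** *For every $M\ge4$, the blocks in (5.2) continue holomorphically, for almost every contributing $\sigma$, to the universal cover of the configuration space. The integral converges there, and*
$$Z(\lambda)=c_M\int K(\lambda,\rho)\,d\mathrm{vol}(\rho). \tag{5.3}$$
*Here $d\mathrm{vol}$ is the symplectic volume on the space of $SU(2)$ representations with the given local eigenvalues, and $c_M>0$ depends only on $M$. Consequently $Z$ is single-valued, Möbius covariant with weights $(\theta_j^2,\theta_j^2)$, and invariant under all permutations of the pairs $(\lambda_j,\theta_j)$.*

*Proof.* Apply Theorem 6 at $\sigma$ and at $\sigma+n$. This gives $\mathcal C(\sigma+n)=\mathcal C(\sigma)\,\kappa_n\tilde\kappa_n$. For unitary $\rho$ we therefore have
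$$\mathcal C(\sigma+n)=\mathcal C(\sigma)\,|\kappa_n|^2 . \tag{5.4}$$

By Goldman [Go], $\sigma\in(0,\frac12)^{M-3}$ and $\eta\in(\mathbb R/2\pi\mathbb Z)^{M-3}$ are action-angle coordinates on a subset of full measure. The range of $\sigma$ is the set where $\prod\mathcal P=1$, and $d\mathrm{vol}$ is a constant multiple of $d\sigma\,d\eta$.

Fix a generic $\sigma$ in this range. By Theorem 3, the holomorphic functions $\tau_\sigma$ are locally bounded on the universal cover, uniformly in $\eta$. By (5.1) and Vitali's theorem, they depend continuously on $\eta$. Their Fourier coefficients in $\eta$ are thus holomorphic on the whole cover, and by (5.1) they continue $\kappa_n\mathcal F(\sigma+n;\lambda)$.

Parseval's identity and (5.4) now give
$$\int K\,\frac{d\eta}{(2\pi)^{M-3}}=\sum_n\mathcal C(\sigma+n)\,|\mathcal F(\sigma+n;\lambda)|^2 .$$
Integrate over $\sigma$. All terms are nonnegative. The function $\mathcal P$ is periodic, and $\mathcal P$, $\mathcal C$ and $\mathcal F$ are even in each $\sigma_k$. So the sum and the integral combine to give (5.3). The right side of (5.3) is finite by Theorem 3.

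The function $K$ depends only on the points, the flat bundle and its exponents. It does not depend on an ordering of the points or on a choice of generators. The symplectic volume is invariant under the mapping class group. Together with (4.6), this proves the last assertion. $\square$
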